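\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notations}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\ve}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\mom}[1]{\big\|#1\big\|_{L^m_\omega}}

\begin{document}

\title[Soliton resolution for mass-supercritical SNLS]{Soliton resolution and blow-up for focusing mass-supercritical stochastic nonlinear Schr\"odinger equations with persistent noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
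\keywords{Soliton resolution, blow-up, mass-supercriticality, stochastic nonlinear Schr\"odinger equations}
\subjclass[2020]{60H15, 35Q55, 35B40, 35B44}

\begin{abstract}
We study the focusing nonlinear Schr\"odinger equation with mass-critical or mass-supercritical, energy-subcritical power, driven by a conservative noise that is white in time and homogeneous in space. For every $H^1$ datum, in every dimension and at every noise strength, we prove an almost sure dichotomy. Either the potential energy is unbounded, or the solution is global, its potential energy tends to zero, and it scatters in $L^2$ to the linear stochastic flow. Thus all non-collapsing solutions satisfy soliton resolution, and no soliton occurs. No symmetry or spectral information is needed. If the power is supercritical and the noise contains all low frequencies, then every nonzero datum of finite variance scatters with positive probability and blows up in finite time with positive probability.
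\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and formulation of main results}

\subsection{Introduction}
This paper concerns the large-time behaviour of the focusing stochastic nonlinear Schr\"odinger equation
\begin{equation}\label{SNLS}\tag{SNLS}
dX=i\Delta X\,dt+i|X|^{p-1}X\,dt-\mu X\,dt+i\sum_{l\ge1}\phi_lX\,dB_l,\qquad X(0)=X_0\in H^1(\R^d),
\end{equation}
where $d\ge1$ and
\[
1+\frac4d\le p<1+\frac4{(d-2)_+}.
\]
The $B_l$ are independent real Brownian motions for a filtration $(\mathcal F_t)$ satisfying the usual conditions, and the integral is It\^o's. The real field $W=\sum_l\phi_lB_l$ has covariance $\min(t,s)\,\mathcal C(x-y)$. The constant $\mu=\mathcal C(0)/2$ makes the product a Stratonovich product, so the mass is conserved. This noise decays neither in time nor in space, and we call it \emph{persistent}.

The linear part of \eqref{SNLS} is the standard model of a beam in a random medium \cite{DP}. The cubic equation with such a noise also describes molecular aggregates subject to thermal fluctuations \cite{BC}.

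Without noise, the soliton resolution conjecture predicts that a bounded global solution splits into solitary waves and radiation. In the mass-supercritical range the ground states are unstable, and one expects generic non-collapsing solutions to scatter. This remains open for large data. Tao \cite{T07} obtained, for $d\ge5$, a decomposition into radiation and an unidentified part that is compact up to translations. The dynamics is understood for radial data slightly above the ground state energy \cite{NS}, and near suitable multi-solitons in one dimension \cite{CM}. A basic obstacle is that other coherent structures, such as breathers, have not been classified.

In the stochastic setting, R\"ockner, Su, Sun and Zhang \cite{RSSZ} constructed mass-supercritical multi-solitons, building on \cite{CMM} and on the (sub)critical case \cite{RSZ}. Their noise decays in space and is square integrable in time, and their solutions are selected path by path from the future of the noise. The motivation of \cite{RSSZ} is soliton resolution for stochastic equations, and the question whether noise destroys soliton dynamics.

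Scattering under conservative noise has been proved for defocusing equations when the noise has finite quadratic variation \cite{HRZ}, or is small and localized in space \cite{FXZ}. In the focusing supercritical case, de Bouard and Debussche \cite{dD05} showed that a nondegenerate noise makes smooth localized data blow up with positive probability; see \cite{FW} for an upper bound on this probability at short times. The competition between blow-up and dispersion was studied numerically in \cite{MRRY}. To our knowledge, no earlier work determines the fate of all the solutions that escape collapse.

We determine it here for persistent noise: almost surely they scatter. We also show that, for a fixed noise of any strength, neither blow-up nor scattering is certain.

\subsection{Main results}
Write $\mathcal C(x)=\int e^{ik\cdot x}\nu(dk)$, where $\nu$ is a finite symmetric measure. We use the following conditions.
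\begin{itemize}
\item[$(A0)$] Smoothness. All moments of $\nu$ are finite.
\item[$(A1)$] Nondegeneracy. The absolutely continuous part of $\nu$ is not zero.
\item[$(A2)$] Low frequencies. For some $c>0$, $\nu\ge c\,dk$ near the origin.
\end{itemize}
Every nonzero Schwartz covariance satisfies $(A0)$ and $(A1)$, and it satisfies $(A2)$ if $\int\mathcal C>0$. \emph{Conditions $(A0)$ and $(A1)$ are assumed throughout.} We fix an orthonormal basis $(e_l)$ of $L^2(\nu)$ with $e_l(-k)=\overline{e_l(k)}$ and put $\phi_l(x)=\int e^{ik\cdot x}e_l(k)\nu(dk)$. Then $\phi_l\in C_b^\infty$ is real, and
\[
\sum_l\phi_l^2=2\mu,\qquad \sum_l|\nabla\phi_l|^2=c_\nu:=\int|k|^2\nu(dk).
\]

\begin{definition}
A solution of \eqref{SNLS} on $[0,\tau^*)$ is an adapted process with paths in $C([0,\tau^*);H^1)$ that satisfies the Duhamel formula up to each member of a sequence of stopping times increasing to $\tau^*$.
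\end{definition}

Section \ref{sec2} constructs the unique maximal solution $X$, with lifetime $\tau^*$. It also constructs the flow $S(t)$ of the linear equation, obtained by deleting $|X|^{p-1}X$. This flow consists of random isometries of $L^2$.

\begin{theorem}[Soliton resolution]\label{thm1}
There is $\delta_*=\delta_*(d,p)>0$ such that, for every $X_0\in H^1$, almost surely exactly one of the following holds.
\begin{itemize}
\item[(C)] \emph{Collapse:} $\displaystyle\limsup_{t\uparrow\tau^*}\|X(t)\|_{L^{p+1}}=\infty$.
\item[(S)] \emph{Scattering:} $\tau^*=\infty$, and there is a random $X_+\in L^2$ such that, as $t\to\infty$,
\[
\|X(t)-S(t)X_+\|_{L^2}=O(t^{-1/2}),\qquad \|X(t)\|_{L^{p+1}}=O(t^{-\delta_*}).
\]
\end{itemize}
\end{theorem}

Let $\Sigma=\{f\in H^1:xf\in L^2\}$.

\begin{theorem}[Both alternatives occur]\label{thm2}\leavevmode
\begin{itemize}
\item[(i)] For all $M,\eta>0$ there is $\ve_0>0$ such that {\rm(S)} has probability at least $1-\eta$ whenever $\|X_0\|_{L^2}\le M$ and $\|\nabla X_0\|_{L^2}\le\ve_0$.
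\item[(ii)] Assume $(A2)$. Then {\rm(S)} has positive probability for every $X_0\in\Sigma$.
\item[(iii)] Assume $(A2)$ and $p>1+4/d$. Then $0<\PP(\tau^*<\infty)<1$ for every nonzero $X_0\in\Sigma$.
\end{itemize}
\end{theorem}

\begin{remark}
By Theorem \ref{thm1}, the potential energy almost surely cannot stay bounded without tending to zero. This excludes multi-solitons, excited states and breathers of bounded scale, with arbitrary trajectories and with any added radiation that tends to zero in $L^{p+1}$. In particular, \eqref{SNLS} has no adapted counterpart of the solutions of \cite{RSSZ}. Theorem \ref{thm2}(ii) applies also to data of negative energy, which blow up in the absence of noise.
\end{remark}

\begin{remark}
The deterministic conjecture is usually stated for solutions bounded in $H^1$. Here the energy has a constant positive drift, see \eqref{ito}, and boundedness of the potential energy is the natural substitute.

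We point out three limits of the results. Alternative (C) includes possible growth in infinite time, which we do not exclude. Convergence to the linear flow is proved in $L^2$, not in $H^1$. Finally, we make no claim about the decaying noises of \cite{RSSZ}.
\end{remark}

\subsection{Strategy of the proof}
The main point is a lower bound on the probability of scattering that is independent of the state. It must be independent of the $H^1$ norm too, since this norm grows with time. We truncate the nonlinearity at a level $L$ of the $L^{p+1}$ norm and work with a Galilean invariant norm $\N$ weaker than $L^2$.

\medskip\noindent{\bf $\bullet$ Dispersion of the linear flow.}
In Section \ref{sec3} we show that $\N(S(t)f)$ decays uniformly over the unit ball of $L^2$. The rate corresponds to spreading over distances $t^{3/2}$, a law known for the mean variance \cite{JK,Fa}. We use the closed moment equations of \cite{DP}, which were analysed in scaling limits in \cite{GS,BN}. For a fixed noise we prove a hypocoercive inequality in the spirit of Nash \cite{Na}, with the trace norm in place of the $L^1$ norm.

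\medskip\noindent{\bf $\bullet$ Escape with uniform probability.}
A state of bounded mass contains boundedly many bubbles in phase space. In Section \ref{sec4} we disperse them by short pulses that travel with the bubbles. By homogeneity, the Cameron--Martin cost of a pulse does not depend on its position or velocity. A bootstrap and L\'evy's zero--one law then give almost sure decay of $\N(X(t))$. An estimate for $\nabla X$ converts this into decay of the potential energy.

\medskip\noindent{\bf $\bullet$ Dilations.}
In Section \ref{sec5} we show that the noise can stretch or compress any datum in $\Sigma$ by an arbitrary factor. Stretching leads to scattering, and compression leads to blow-up. Combining control with the virial identity is the method of \cite{dD05}. Quadratic phases were used to produce scattering in \cite{CW}, and to produce small-time dilations in \cite{BP}.

\begin{notation}
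We write $\|\cdot\|_a$ for the $L^a(\R^d)$ norm and $\jb{t}=(1+|t|^2)^{1/2}$. Set
\[
r=p+1,\qquad s_0=d\Big(\frac12-\frac1r\Big)\in(0,1),\qquad q_0=\frac2{s_0},\qquad \beta=\frac{3s_0}2 .
\]
The pair $(q_0,r)$ is admissible, and $2<q_0\le r$. Fix $q\in(2,q_0)$ so close to $q_0$ that
\begin{equation}\label{exp}
\kappa:=q/q_0'\in(1,p],\qquad \kappa\beta>3/2,\qquad \sigma:=2/q<\min(1,\beta).
\end{equation}
This is possible because $\kappa\uparrow q_0-1$, $\kappa\beta\to3-3s_0/2$ and $\sigma\to s_0$ as $q\uparrow q_0$. Define
\[
\N(g)=\big\|e^{-|\tau|}e^{i\tau\Delta}g\big\|_{L^q_\tau(\R;L^r)} .
\]
Then $\N(g)\le C\|g\|_2$ and $\N(e^{it\Delta}g)\le e^{|t|}\N(g)$. On $[0,h]$ we use the norms
\[
\|Y\|_{\mathcal S_h}=\sup_t\|Y(t)\|_2+\|Y\|_{L^{q_0}L^r},\qquad \|Y\|_{\N_h}=\sup_t\N(Y(t))+\|Y\|_{L^qL^r}.
\]
Let $\mathcal H$ be the space of real functions $v=\sum c_l\phi_l$, with norm $\|c\|_{\ell^2}$. Equivalently, $v=\int e^{ik\cdot x}e(k)\nu(dk)$ with $e(-k)=\overline{e(k)}$, and the norm is $\|e\|_{L^2(\nu)}$. This norm is translation invariant and controls every $C^j_b$ norm. Constants may depend on $d,p,\nu$.
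\end{notation}

\section{Local theory}\label{sec2}

This section constructs the solutions and collects the estimates on bounded time intervals.

\subsection{The linear equation}
Consider
\begin{equation}\label{lin}
dY=(i\Delta Y+i\psi Y-\mu Y+H_1+H_2)\,dt+\sum_l(i\phi_lY+G_l)\,dB_l,\qquad Y(0)=Y_0\in L^2,
\end{equation}
where $\psi$ is real and deterministic, and $H_1,H_2,G$ are progressively measurable.

\begin{lemma}\label{lem:lin}
Let $0<h\le1$, $m\ge2$ and $\|\psi\|_{L^1(0,h;L^\infty)}\le A$. Suppose that
\[
\mathcal R:=\|H_1\|_{L^1L^2}+\|H_2\|_{L^{q_0'}L^{r'}}+\|G\|_{L^2(0,h;\ell^2L^2)}\in L^m_\omega .
\]
Then \eqref{lin} has a unique solution in $L^m_\omega(\mathcal S_h)$. It is continuous in $L^2$, and with $C=C(m,A)$,
\begin{align}
\mom{\|Y\|_{\mathcal S_h}}&\le C\big(\|Y_0\|_2+\mom{\mathcal R}\big),\label{linS}\\
\mom{\|Y\|_{\N_h}}&\le C\big(\N(Y_0)+\mom{\mathcal R}\big)\qquad\text{if }\psi=0.\label{linN}
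\end{align}
If $\|H_2(t)\|_{r'}\le C_1\|Y(t)\|_r$, then $H_2$ may be omitted from $\mathcal R$. The constant then depends on $C_1$, but it is at most doubled when $h$ is small in terms of $C_1$.
\end{lemma}

\begin{proof}
In $\mathbb B=L^a(L^b)$ with $2\le a,b<\infty$, the Burkholder--Davis--Gundy inequality \cite{NVW} reads
\[
\Big\|\sup_{t\le h}\Big\|\int_0^t\sum_lG_l\,dB_l\Big\|_{\mathbb B}\Big\|_{L^m_\omega}\le C\Big\|\Big(\int_0^h\Big\|\Big(\sum_l|G_l|^2\Big)^{1/2}\Big\|_{\mathbb B}^2ds\Big)^{1/2}\Big\|_{L^m_\omega}.
\]
As in \cite{BM,Ho}, apply it to $e^{-is\Delta}G_l(s)$ in $L^2$ and to $\mathbf 1_{s\le t}e^{i(t-s)\Delta}G_l(s)$ in $L^{q_0}_tL^r$. With Strichartz's estimates, this bounds the stochastic convolution of $G$ in $L^m_\omega(\mathcal S_h)$ by $C\mom{\mathcal R}$. On a subinterval $I$, the terms linear in $Y$ carry the factor $|I|^{1/2}+\|\psi\|_{L^1(I;L^\infty)}$. Contraction on boundedly many subintervals gives existence, uniqueness and \eqref{linS}.

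Parseval's identity in $L^2(\nu)$ and Galilean invariance give
\[
\sum_l|e^{i\tau\Delta}(\phi_lg)(x)|^2=\int|e^{i\tau\Delta}g(x-2\tau k)|^2\nu(dk).
\]
By Minkowski's inequality, the square root of this sum has norm at most $\sqrt{2\mu}\,\N(g)$ in $L^q(e^{-q|\tau|}d\tau;L^r)$. Apply the inequality above in this space and in $L^q(I;L^r)$. The terms linear in $Y$ then contribute at most $C|I|^{1/2}\mom{\sup_I\N(Y)}$ to the left side of \eqref{linN}. The other inhomogeneous terms are bounded as before. Absorption and iteration give \eqref{linN}.

Since $q_0'<q<q_0$, under the last hypothesis $H_2$ carries a positive power of $|I|$ in both estimates. It is absorbed in the same way.
\end{proof}

For $\psi=H_1=H_2=G=0$, It\^o's formula shows that the $L^2$ norm is conserved. Extending from a countable dense set, we obtain strongly continuous families of random linear isometries $S(t,n)$, for $t\ge n\in\mathbb N$. They are independent of $\mathcal F_n$, and $S(t):=S(t,0)$ equals $S(t,n)S(n)$.

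\subsection{The truncated equation}
Let $\chi$ be a Lipschitz cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
F_L(g)=\chi(\|g\|_r/L)\,|g|^{p-1}g .
\]
For real $a,b$, the operator $J=(a+4bt)\nabla-2ibx$ commutes with $i\partial_t+\Delta$. If $a+4bt\ne0$, it is a multiple of $\nabla$ conjugated by a quadratic phase. H\"older's inequality and $\kappa\le p$ therefore give
\begin{equation}\label{F}
\begin{gathered}
\|F_L(g)-F_L(g')\|_{r'}\le C_L\|g-g'\|_r,\qquad \|F_L(g)\|_{r'}\le C_L\|g\|_r^\kappa,\\
\|JF_L(g)\|_{r'}\le C_L\min(1,\|g\|_r^{\kappa-1})\,\|Jg\|_r .
\end{gathered}
\end{equation}

By Lemma \ref{lem:lin} and the first bound, Picard iteration in $L^m_\omega(\mathcal S_h)$ converges for \eqref{SNLS} with nonlinearity $F_L$. The step $h$ does not depend on the datum. We obtain a unique global solution $X^L$, which depends continuously on $X_0\in L^2$ and is a Markov process. It\^o's formula for mollifications of $X^L$ gives $\|X^L(t)\|_2=\|X_0\|_2$.

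Let $X_0\in H^1$ and $b=0$, or let $X_0\in\Sigma$ and $b\in\R$. The last bound in \eqref{F} controls $J$ applied to the Picard iterates, uniformly in $L^m_\omega(\mathcal S_h)$. In the limit, $JX^L$ solves \eqref{lin} with
\begin{equation}\label{Jeq}
H_1=0,\qquad H_2=iJF_L(X^L),\qquad G_l=i(a+4bt)X^L\nabla\phi_l .
\end{equation}
Hence $X^L$ is continuous in $H^1$, respectively in $\Sigma$.

Put $\tau_L=\inf\{t:\|X^L(t)\|_r\ge L\}$. By uniqueness the processes $X^L$ are consistent. They define the unique maximal solution $X=X^L$ on $[0,\tau_L]$, with $\tau^*=\sup_L\tau_L$. If $\sup_{t<\tau^*}\|X(t)\|_r<L$, then $\tau_L=\infty$ and $X=X^L$.

\begin{lemma}\label{lem:step}
Let $X_0\in H^1$ with $\|X_0\|_2\le M$, and let $m\ge2$. With $C=C(m,M,L)$,
\begin{gather*}
\mom{\|X^L\|_{\N_1}}\le C\N(X_0),\qquad \mom{\sup_{t\le1}\|X^L(t)-S(t)X_0\|_2}\le C\N(X_0)^\kappa,\\
\mom{\|\nabla X^L\|_{\N_1}}\le C\big(1+\N(\nabla X_0)\big),\\
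\mom{\|\nabla X^L(1)-S(1)\nabla X_0\|_2}\le C\big(1+\N(X_0)^{\kappa-1}\N(\nabla X_0)\big).
\end{gather*}
\end{lemma}

\begin{proof}
The first and third bounds follow from \eqref{linN}, \eqref{F} and \eqref{Jeq}. The two differences solve \eqref{lin} with zero data. Since $\kappa q_0'=q$,
\[
\|F_L(X^L)\|_{L^{q_0'}L^{r'}}\le C\|X^L\|_{L^qL^r}^\kappa,\qquad \|\nabla F_L(X^L)\|_{L^{q_0'}L^{r'}}\le C\|X^L\|_{L^qL^r}^{\kappa-1}\|\nabla X^L\|_{L^qL^r}.
\]
Now use \eqref{linS} and H\"older's inequality in $\omega$.
\end{proof}

\subsection{Steering by the noise}

\begin{lemma}\label{lem:steer}
Let $\mathcal X$ be $L^2$ or $\Sigma$, and let $X_0\in\mathcal X$ and $0<h\le1$. Suppose that $\psi$ is deterministic with $\|\psi(t)\|_{\mathcal H}\le A/h$. Let $u$ solve
\[
i\partial_tu+\Delta u+\psi u=0,\qquad u(0)=X_0 .
\]
There is a probability measure $\Q\sim\PP$ such that $\PP(\mathcal A)\ge e^{-A^2/h}\Q(\mathcal A)^2$ for every event $\mathcal A$, and
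\[
\E_\Q\sup_{t\le h}\|X^L(t)-u(t)\|_{\mathcal X}\le C(A,L)\,h^{\theta}\|X_0\|_{\mathcal X},\qquad \theta=\min(\tfrac12,1-s_0).
\]
Moreover $\sup_{t\le h}\|u(t)\|_{\mathcal X}\le C(A)\|X_0\|_{\mathcal X}$. If $\psi=v/h$ with $v\in\mathcal H$ fixed, then $u(h)\to e^{iv}X_0$ in $\mathcal X$ as $h\to0$.
\end{lemma}

\begin{proof}
Write $\psi(t)=\sum c_l(t)\phi_l$. Girsanov's theorem gives $\Q$ under which the processes $B_l-\int_0^{t\wedge h} c_l$ are independent Brownian motions. Also $\E(d\Q/d\PP)^2\le e^{A^2/h}$, so the first claim follows from Cauchy--Schwarz.

Under $\Q$, the equation for $X^L$ has the extra potential $\psi$, with $\|\psi\|_{L^1W^{1,\infty}}\le CA$. By \eqref{linS}, $\|X^L\|_{\mathcal S_h}$ has second moment at most $C\|X_0\|_2^2$. The difference $X^L-u$ solves \eqref{lin} with zero datum and
\[
H_1=-\mu u,\qquad H_2=iF_L(X^L),\qquad G_l=i\phi_lu .
\]
These terms gain the factors $h$, $h^{1-s_0}$ and $h^{1/2}$. This proves the estimate in $L^2$.

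For $\Sigma$, repeat the argument after applying $J=\nabla$ and $J=2t\nabla-ix$. Besides \eqref{Jeq}, the only new term in the equation of the difference is $i(a+4bt)(X^L-u)\nabla\psi$. It is $O(h^\theta)$ in $L^1L^2$ by the case just proved.

The bound on $u$ follows from Gronwall's lemma. For Schwartz $X_0$, the function $e^{itv/h}X_0$ solves the equation of $u$ up to an error $O(h)$ in $L^1(0,h;\mathcal X)$. The last claim follows by density.
\end{proof}

\section{Dispersion of the linear flow}\label{sec3}

The aim of this section is the following estimate, which has no analogue for $e^{it\Delta}$.

\begin{theorem}[Uniform dispersion]\label{thm:disp}
For all $m<\infty$ and $\ve>0$,
\[
\mom{\N(S(t)f)}\le C_{m,\ve}\jb{t}^{-\beta+\ve}\|f\|_2,\qquad t\ge0,\quad f\in L^2 .
\]
Moreover, for each $t$ the isometry $S(t)$ is almost surely unitary.
\end{theorem}

\subsection{The smoothed intensity}
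Fix an even Schwartz function $\Psi\ge0$ with $\int\Psi=1$ and with $\widehat\Psi$ supported in the unit ball. For $\Lambda\ge1$ put
\[
\Psi_\Lambda=\Lambda^d\Psi(\Lambda\,\cdot),\qquad I_\Lambda g(\tau)=\Psi_\Lambda*|e^{i\tau\Delta}g|^2 .
\]

\begin{lemma}\label{lem:dens}
There is $\sigma_1>0$ such that
\[
\N(g)^2\le C\Lambda^{-\sigma_1}\|g\|_2^2+\|I_\Lambda g\|_{L^{q/2}(e^{-q|\tau|}d\tau;L^{r/2})}.
\]
\end{lemma}

\begin{proof}
Let $u=e^{i\tau\Delta}g$, and let $u_Q$ be its Fourier restriction to a cube $Q$. Fix $\ell\in(\frac{d+3}{d+1},\frac{d+2}d)$ and put $\sigma_0=\frac{d+2}\ell-d\in(0,1)$. Tao's bilinear theorem \cite{T03}, which is classical for $d=1$, states that
\[
\|u_Q\overline{u_{Q'}}\|_{L^\ell_{\tau,x}}\le C\lambda^{-\sigma_0}\|g_Q\|_2\|g_{Q'}\|_2
\]
for cubes of side $\lambda$ at a distance comparable to $\lambda$. A Whitney decomposition as in \cite{TVV} gives $|u|^2=\sum_{\lambda\in2^{\mathbb Z}}U_\lambda$, where $U_\lambda$ is a sum of such products with boundedly many $Q'$ for each $Q$. So $\|U_\lambda\|_{L^\ell}\le C\lambda^{-\sigma_0}\|g\|_2^2$, and $U_\lambda$ has spatial frequencies $O(\lambda)$. By Bernstein's inequality,
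\[
\big\||u|^2-I_\Lambda g\big\|_{L^\ell_{\tau,x}}\le C\sum_\lambda\lambda^{-\sigma_0}\min(1,\lambda/\Lambda)\|g\|_2^2\le C\Lambda^{-\sigma_0}\|g\|_2^2 .
\]

The same difference is $O(\|g\|_2^2)$ in $L^{\bar q/2}L^{\bar r/2}$ for each admissible pair $(\bar q,\bar r)$. Interpolate with a small weight on $L^\ell_{\tau,x}$, and choose $\bar r$ near $r$ so that the resulting space exponent is $r/2$. The resulting time exponent is near $q_0/2$, hence larger than $q/2$. H\"older's inequality in $\tau$ ends the proof.
\end{proof}

Let $\varphi=\pi^{-d/4}e^{-|x|^2/2}$. For $z=(y,\xi)\in\R^{2d}$ put $\varphi_z=e^{i\xi\cdot x}\varphi(x-y)$, and define
\[
[g]=\sup_z|\jb{g,\varphi_z}|\le\|g\|_2 .
\]

\begin{lemma}\label{lem:gabor}
If $(g_n)$ is bounded in $L^2$ and $[g_n]\to0$, then $\N(g_n)\to0$.
\end{lemma}

\begin{proof}
For fixed $\Lambda$, the functions $I_\Lambda g_n(\tau)$ are bounded in $L^1\cap L^\infty$. By Lemma \ref{lem:dens}, it suffices to show that $\int_{-T}^T\|I_\Lambda g_n\|_2^2\,d\tau\to0$ for each $T$. In the coordinates $(x_1\pm x_2)/\sqrt2$, this integral equals $\jb{(1\otimes B)(g_n\otimes g_n),g_n\otimes g_n}$, where
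\[
B=\int_{-T}^Te^{-i\tau\Delta}\,a\,e^{i\tau\Delta}d\tau,\qquad a=(\Psi_\Lambda*\Psi_\Lambda)(\sqrt2\,\cdot).
\]

The operator $B$ is compact. Indeed $B=\mathcal T^*\mathcal T$ with $\mathcal Tg=a^{1/2}e^{i\tau\Delta}g$. The part of $\mathcal T\mathcal T^*$ with $|\tau-\tau'|\le\delta$ has norm $O(\delta)$. The rest is Hilbert--Schmidt, by the formula for the free kernel.

The $\varphi_z$ span a dense subspace. So it suffices to show that the pairing of $g_n\otimes g_n$ with a fixed $\varphi_z$ in the second variable tends to zero in $L^2$. We use the identity $\int|\jb{g,\varphi_{z'}}|^2dz'=(2\pi)^d\|g\|_2^2$ and the rotation invariance of the Gaussian. They show that the squared norm of this pairing is
\[
(2\pi)^{-d}\int|\jb{g_n,\varphi_{(z'+z)/\sqrt2}}|^2\,|\jb{g_n,\varphi_{(z'-z)/\sqrt2}}|^2dz'\le C[g_n]^2\|g_n\|_2^2 .\qedhere
\]
\end{proof}

\subsection{Moment equations}
Fix $n\ge2$, and let
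\[
E=\Big\{x\in(\R^d)^n:\sum_jx_j=0\Big\},\qquad D=\dim E=(n-1)d .
\]
Permutations $\pi$ of the $n$ points act orthogonally on $E$. Let $U(t)$ be the isometric flow on $L^2(E)$ of the Stratonovich equation
\[
dw=i\Delta w\,dt+i\sum_l\Phi_lw\circ dB_l,\qquad \Phi_l(x)=\sum_j\phi_l(x_j).
\]
It exists because $\sum_l\Phi_l^2$ is bounded. We identify operators on $L^2(E)$ with their kernels, and write $\|\cdot\|_{\rm tr}$ for the trace norm. It\^o's formula gives
\begin{equation}\label{Pt}
\E\big[U(t)w\otimes\overline{U(t)w'}\big]=\mathcal P_t(w\otimes\overline{w'}),\qquad \mathcal P_t=e^{t(i\mathcal L-\Gamma)},\qquad \mathcal L=\Delta_x-\Delta_y,
\end{equation}
where
\[
\Gamma(x,y)=\frac12\sum_l\big(\Phi_l(x)-\Phi_l(y)\big)^2=\frac12\int\Big|\sum_j\big(e^{ik\cdot x_j}-e^{ik\cdot y_j}\big)\Big|^2\nu(dk).
\]
Thus $\mathcal P_t$ contracts both the $L^2(E\times E)$ norm and the trace norm. Its adjoint is $\mathcal P_t^*\rho=\overline{\mathcal P_t\bar\rho}$.

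For $g\in L^2(\R^d)$, the kernel
\[
\rho_g(x,y)=\int_{\R^d}\prod_jg(z+x_j)\overline{g(z+y_j)}\,dz,\qquad x,y\in E,
\]
defines a nonnegative operator of trace $n^{-d/2}\|g\|_2^{2n}$. The computation \eqref{Pt} also applies to $(S(t)f)^{\otimes n}$ on $\R^{nd}$. The function $\Gamma$ is invariant under a common translation of all $2n$ points. Taking the partial trace over the centre of mass therefore gives
\begin{equation}\label{rho}
\E\rho_{S(t)f}=\mathcal P_t\rho_f .
\end{equation}

By $(A0)$ we have $\Gamma\le C\min(1,|x-y|^2)$. For a lower bound, put
\[
\delta(x,y)=\min_\pi|x-\pi y|,\qquad \mathcal Z_\varkappa=\{(x,y):|x_i-x_j|<\varkappa\text{ for some }i\ne j\}.
\]

\begin{lemma}\label{lem:gamma}
For each $\varkappa>0$ there is $c_\varkappa>0$ such that $\Gamma\ge c_\varkappa\min(1,\delta^2)$ outside $\mathcal Z_\varkappa$.
\end{lemma}

\begin{proof}
Suppose that $\Gamma/\min(1,\delta^2)\to0$ along a sequence outside $\mathcal Z_\varkappa$. By $(A1)$, $\nu\ge\nu_0(k)dk$ for some nonzero, bounded, compactly supported $\nu_0\ge0$. Pass to a subsequence along which each difference of two of the $2n$ points converges or tends to infinity. This divides the points into clusters. By the Riemann--Lebesgue lemma, the contributions of distinct clusters to the sum defining $\Gamma$ are asymptotically orthogonal in $L^2(\nu_0dk)$.

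Suppose first that $\delta$ stays away from zero. After recentring, each cluster gives a limiting exponential sum. It vanishes on a set of positive measure, hence identically. So within each cluster the limits of the $x_j$ and of the $y_j$ agree with multiplicity. This forces $\delta\to0$, a contradiction.

If $\delta\to0$, relabel so that $y=x+\delta u$ with $|u|=1$, and assume $u\to u^\infty$. Divide the sum by $\delta$. Each cluster now gives an identity $\sum_j(k\cdot u_j^\infty)e^{ik\cdot a_j}\equiv0$, in which the $a_j$ are $\varkappa$-separated. Hence $u^\infty=0$, again a contradiction.
\end{proof}

\subsection{Decay of the averaged evolution}
The modes that $\Gamma$ damps slowly are measured by
\[
\Theta(\rho)=\max_\pi\ \operatorname*{ess\,sup}_{|\zeta|\le1,\ b\in E}\Big|\int_Ee^{-i\zeta\cdot a}\rho\big(a+b,\pi(a-b)\big)\,da\Big| .
\]
Cauchy--Schwarz for kernels of rank one gives $\Theta(\rho)\le\|\rho\|_{\rm tr}$.

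\begin{proposition}\label{prop:nash}
For $0<\ve<1$, $B\ge1$, $t\ge1$ and $\rho$ of trace class,
\begin{equation}\label{nash}
\|\mathcal P_t\rho\|_{L^2}\le C_{B,\ve}\,t^{-B}\|\rho\|_{L^2}+Ct^{-D(1-\ve)}\sup_{s\le t}\Theta(\mathcal P_s\rho).
\end{equation}
Consequently, for every $A$ of trace class,
\begin{equation}\label{dual}
|\operatorname{tr}(A\,\mathcal P_t\rho)|\le C_\ve t^{-2D(1-\ve)}\|A\|_{\rm tr}\|\rho\|_{\rm tr}.
\end{equation}
\end{proposition}

\begin{proof}
Write $\rho(t)=\mathcal P_t\rho$, and let $\|\cdot\|$ be the $L^2(E\times E)$ norm. For a large integer $T$ put
\[
\varrho=T^{-1/2},\qquad \Theta_T=\sup_{t\le T}\Theta(\rho(t)),\qquad \mathcal D=\int_0^T\!\!\iint\Gamma|\rho|^2=\tfrac12\big(\|\rho(0)\|^2-\|\rho(T)\|^2\big).
\]
We estimate $\int_0^T\|\rho\|^2$ region by region.

\smallskip\noindent(i) \emph{The set $\mathcal Z_\varkappa$.} Let $\mathbf 1_{ij}$ be the indicator of $|x_i-x_j|<\varkappa$. The dispersive estimate in the variable $x_i-x_j$ gives
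\[
\|\mathbf 1_{ij}e^{it\mathcal L}\mathbf 1_{ij}\|_{L^2\to L^2}\le\min(1,C\varkappa^d|t|^{-d/2}).
\]
The $TT^*$ argument and Schur's test yield $\int_0^1\|\mathbf 1_{\mathcal Z_\varkappa}e^{it\mathcal L}\rho\|^2dt\le\eta(\varkappa)\|\rho\|^2$, where $\eta(\varkappa)\to0$ as $\varkappa\to0$. By Duhamel's formula,
\[
\|\rho(j+t)-e^{it\mathcal L}\rho(j)\|^2\le C\int_j^{j+1}\!\!\iint\Gamma|\rho|^2,\qquad 0\le t\le1 .
\]
Sum over $j$, and use Lemma \ref{lem:gamma} on $\{\delta\ge2\varrho\}\setminus\mathcal Z_\varkappa$. We obtain
\begin{equation}\label{Iest}
\mathcal I:=\int_0^T\!\!\iint_{\mathcal Z_\varkappa\cup\{\delta\ge2\varrho\}}|\rho|^2\le2\eta(\varkappa)T\|\rho(0)\|^2+C_\varkappa T\mathcal D .
\end{equation}

\smallskip\noindent(ii) \emph{The strips $|x-\pi y|\le2\varrho$.} The substitution $y\mapsto\pi y$ preserves $\mathcal L,\Gamma,\delta,\mathcal Z_\varkappa$ and $\Theta$. So we may take $\pi$ to be the identity. Write $x=a+b$ and $y=a-b$, and take the Fourier transform in $a$. Then
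\[
\partial_t\hat\rho+\zeta\cdot\nabla_b\hat\rho=-\widehat{\Gamma\rho}.
\]
The region $|b|\le\varrho$, $|\zeta|\le6\varrho/T$ contributes at most $CT\varrho^D(\varrho/T)^D\Theta_T^2=CT^{1-2D}\Theta_T^2$.

For $|\zeta|>6\varrho/T$ and $|b|\le\varrho$, follow the characteristic from $(t,b)$ for the time $3\varrho/|\zeta|\le T/2$. Go forward if $t\le T/2$ and backward otherwise. The characteristic stays in $|b|\le4\varrho$ and ends in $2\varrho\le|b|\le4\varrho$. For fixed $\zeta$, the map to the endpoint is a translation on each half of $[0,T]$. By Plancherel's theorem, these frequencies contribute at most
\[
C\int_0^T\!\!\iint_{2\varrho\le|b|\le4\varrho}|\rho|^2+CT^2\int_0^T\!\!\iint_{|b|\le4\varrho}\Gamma^2|\rho|^2\le C\mathcal I+CT\mathcal D .
\]
For the second term we used $\Gamma\le C\varrho^2$. For the first we assumed $\varrho\le\varkappa/16$. Then $\delta=|x-y|\ge4\varrho$ on the part of the annulus outside $\mathcal Z_\varkappa$. The constants $C$ in (ii) do not depend on $\varkappa$.

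\smallskip\noindent(iii) \emph{Conclusion.} Since $\|\rho(t)\|$ is nonincreasing, (i) and (ii) give
\[
\|\rho(T)\|^2\le C\eta(\varkappa)\|\rho(0)\|^2+C_\varkappa\mathcal D+CT^{-2D}\Theta_T^2 .
\]
Fix $\varkappa$ with $C\eta(\varkappa)\le1/2$ and insert the formula for $\mathcal D$. For all large $T$,
\[
\|\rho(T)\|^2\le\vartheta\|\rho(0)\|^2+CT^{-2D}\Theta_T^2,\qquad \vartheta=\frac{C_\varkappa+1}{C_\varkappa+2}<1 .
\]
Iterating $\lfloor t/T\rfloor$ times with $T=\lfloor t^{1-\ve}\rfloor$ proves \eqref{nash}.

In particular, $\mathcal P_{t/2}$ and $\mathcal P_{t/2}^*$ map the trace class to $L^2$ with norm $O(t^{-D(1-\ve)})$. Since $\operatorname{tr}(A\mathcal P_t\rho)=\jb{\mathcal P_{t/2}\rho,\mathcal P_{t/2}^*A^*}$, we get \eqref{dual}.
\end{proof}

Fix $t\ge1$. Divide the frequency space of $E$ into cubes $Q_j$ of side $\sqrt t$, indexed by $j\in\mathbb Z^D$. Let $\xi_j$ be their centres and $P_j$ the corresponding Fourier projections.

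\begin{lemma}\label{lem:mom}
For $0\le s\le t$ and every $B\ge1$,
\[
\big(\E\|P_{j'}U(s)P_jw\|^2\big)^{1/2}\le C_B\jb{j-j'}^{-B}\|P_jw\| .
\]
\end{lemma}

\begin{proof}
Let $\varpi_0(\xi)=(1+|\xi-\xi_j|^2/t)^B$ and $\varpi=\varpi_0/(1+\eta\varpi_0)$. Uniformly in $\eta>0$,
\[
|\nabla^2\varpi|\le C\varpi/t,\qquad \varpi(\xi+k)\le C\jb{k}^{2B}\varpi(\xi).
\]
Put $\Pi=\varpi(-i\nabla)$ and $w_s=U(s)P_jw$. By It\^o's formula, $\frac d{ds}\E\jb{\Pi w_s,w_s}$ is the expectation at $w_s$ of the quadratic form of
\[
-\frac12\sum_l[\Phi_l,[\Phi_l,\Pi]]=-\frac12\sum_{a,b=1}^n\int[e^{-ik\cdot x_a},[e^{ik\cdot x_b},\Pi]]\,\nu(dk).
\]
Each double commutator on the right is a modulation composed with a second difference of $\varpi$, with steps of size $O(|k|)$. Its quadratic form is therefore bounded by $Ct^{-1}\jb{k}^C\jb{\Pi w_s,w_s}$. By $(A0)$ and Gronwall's lemma, $\E\jb{\Pi w_s,w_s}\le C\|P_jw\|^2$. Let $\eta\to0$.
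\end{proof}

\subsection{Proof of Theorem \ref{thm:disp}}
We first claim that, for all $n\ge2$ and $A_0,\ve>0$,
\begin{equation}\label{int}
\E\|I_\Lambda(S(t)f)(\tau)\|_n^n\le Ct^{-3D/2+\ve}\|f\|_2^{2n},\qquad t\ge1,\quad 1\le\Lambda\le t^{A_0},\quad\tau\in\R .
\end{equation}

Let $a(x)=\int\prod_j\Psi_\Lambda(z+x_j)\,dz$ for $x\in E$, and let $A=e^{-i\tau\Delta}ae^{i\tau\Delta}$. Then $\|I_\Lambda g(\tau)\|_n^n=n^{d/2}\operatorname{tr}(A\rho_g)$. We have $0\le a\le C\Lambda^D$ and $\int_Ea=n^{-d/2}$, and $\hat a$ is supported in $|\zeta|\le\sqrt n\Lambda$. By \eqref{Pt}, \eqref{rho} and the spectral decomposition of $\rho_f$, it suffices to bound $\E\jb{AU(t)w,U(t)w}$ for unit vectors $w$.

Put $w_j=P_jw$. Let $\widetilde P_j$ be the projection onto $\widetilde Q_j=\bigcup_{|j'-j|\le t^\ve}Q_{j'}$. Lemma \ref{lem:mom} and Young's inequality show that $U(t)w-\sum_j\widetilde P_jU(t)w_j$ is $O(t^{-B})$ in $L^2_\omega L^2$, for every $B$. As $0\le A\le Ct^{A_0D}$, this error is negligible. It remains to estimate
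\[
\sum_{j,j'}\operatorname{tr}\big(A_{j'j}\,\mathcal P_t(w_j\otimes\overline{w_{j'}})\big),\qquad A_{j'j}=\widetilde P_{j'}A\widetilde P_j .
\]
The operator $a^{1/2}\widetilde P_j$ has squared Hilbert--Schmidt norm $C|\widetilde Q_j|$. Hence $\|A_{j'j}\|_{\rm tr}\le Ct^{(1/2+\ve)D}$. Also $A_{j'j}=0$ unless $|j-j'|\le C(\Lambda+t^\ve)$.

Call $(j,j')$ \emph{near} if $\operatorname{dist}(\widetilde Q_j,\pi\widetilde Q_{j'})\le1$ for some $\pi$. Each index belongs to $O(t^{\ve D})$ near pairs. By \eqref{dual} and Cauchy--Schwarz, the near pairs contribute at most
\[
Ct^{\ve D}\,t^{(1/2+\ve)D}\,t^{-2D(1-\ve)}=Ct^{-3D/2+4\ve D}.
\]

For any other pair, $\Theta\big(\widetilde P_jU(s)w_j\otimes\overline{\widetilde P_{j'}U(s)w_{j'}}\big)=0$, by the separation of the Fourier supports. So \eqref{Pt} and Lemma \ref{lem:mom} give
\[
\sup_{s\le t}\Theta\big(\mathcal P_s(w_j\otimes\overline{w_{j'}})\big)\le C_Bt^{-B}\|w_j\|\|w_{j'}\| .
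\]
By \eqref{nash}, the $L^2$ norm of $\mathcal P_t(w_j\otimes\overline{w_{j'}})$ obeys the same bound. Each index has only polynomially many partners with $A_{j'j}\neq0$, so these pairs are negligible. This proves \eqref{int}.

Now let $\|f\|_2=1$, $t\ge1$ and $n\ge\max(m,r)$. Define $\theta\in(0,1)$ by $\theta(1-1/n)=1-2/r$. Mass conservation and H\"older's inequality give $\|I_\Lambda\|_{r/2}\le\|I_\Lambda\|_n^\theta$, where $I_\Lambda=I_\Lambda(S(t)f)$. Apply Lemma \ref{lem:dens} with $\Lambda=t^{2\beta/\sigma_1}$, then Jensen's inequality and \eqref{int}. Since $D\theta/n=d(1-2/r)=2s_0$,
\[
\big\|\N(S(t)f)^2\big\|_{L^n_\omega}\le Ct^{-2\beta}+Ct^{-3s_0+\ve}\le Ct^{-2\beta+\ve}.
\]
For $t\le1$ the estimate follows from $\N\le C\|\cdot\|_2$.

Finally, \eqref{Pt} and the formula for $\mathcal P_t^*$ also hold for $S(t)$ on $L^2(\R^d)$. They give $\E|\jb{S(t)f,g}|^2=\E|\jb{S(t)\bar g,\bar f}|^2$. Summing over $f$ in an orthonormal basis yields $\E\|S(t)^*g\|_2^2=\|g\|_2^2$. Thus the contraction $S(t)^*$ is almost surely isometric on a countable dense set, and $S(t)$ is unitary. \qed

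\section{Uniform estimates for the truncated equation}\label{sec4}

In this section $X=X^L$, with $X_0\in H^1$ and $\|X_0\|_2\le M$. Constants may depend on $M$ and $L$. They do not depend on $\|\nabla X_0\|_2$ unless this is stated.

\subsection{Escape with uniform probability}

\begin{proposition}\label{prop:kick}
For every $\delta>0$ there is $c>0$ such that $\PP(\N(X(1))\le\delta)\ge c$ for all such $X_0$.
\end{proposition}

\begin{proof}
Lemma \ref{lem:step} gives $\E[\N(X(1))\,|\,\mathcal F_h]\le C\N(X(h))$ for $h\le1$. By Lemma \ref{lem:gabor}, there is therefore $\ve>0$ such that
\[
\PP(\N(X(1))\le\delta)\ge\tfrac12\PP([X(h)]\le3\ve),\qquad 0<h\le1 .
\]
It suffices to prove the following. Every sequence of data $f_n$ has a subsequence such that, for some $h$, the probabilities $\PP([X_n(h)]\le3\ve)$ are bounded below. Here $X_n$ is the solution with datum $f_n$.

\smallskip\noindent(i) \emph{Bubbles.} For $z=(y,\xi)$, let
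\[
\mathcal G_t(z)g=e^{i(\xi\cdot x-|\xi|^2t)}g(x-y-2t\xi).
\]
Passing to subsequences, we successively choose sequences $z_n^j=(y_n^j,\xi_n^j)$ such that
\[
|z_n^i-z_n^j|\to\infty\quad(i\ne j),\qquad \mathcal G_0(z_n^j)^{-1}f_n\rightharpoonup f^j,\qquad \|f^j\|_2>\ve .
\]
Asymptotic orthogonality gives $\sum\|f^j\|_2^2\le M^2$, so the process stops after some number $N\ge0$ of steps. Then, if $z_n$ diverges from every $z_n^j$ along a subsequence, all weak limits of $\mathcal G_0(z_n)^{-1}f_n$ along it have norm at most $\ve$.

\smallskip\noindent(ii) \emph{One pulse.} By $(A1)$ there is a bounded symmetric set $O$ on which $\nu$ is nonzero and absolutely continuous. The function $v=\int_Oe^{ik\cdot x}\nu(dk)\in\mathcal H$ is real analytic, nonzero, and vanishes at infinity. Hence its Hessian vanishes only on a closed null set.

Suppose that $f$ is smooth and supported in a ball on which $|\partial_e^2v|\ge c>0$ for some direction $e$. Van der Corput's lemma in that direction gives $[e^{iAv}f]=O(A^{-1/2})$. Such functions span a dense subspace, so $[e^{iAv}f]\to0$ as $A\to\infty$ for every $f\in L^2$. Fix $A$ such that $[e^{iAv}f^j]\le\ve/2$ for all $j\le N$.

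Let $T_h$ be the deterministic propagator on $[0,h]$ with potential $Av/h$. By Lemma \ref{lem:steer}, $[T_hf^j]\le\ve$ for all $j\le N$ and all small $h$.

\smallskip\noindent(iii) \emph{Travelling pulses.} Let $T_{h,n}$ be the propagator on $[0,h]$ with potential
\[
\psi_n(t,x)=\frac Ah\sum_{j\le N}v(x-y_n^j-2t\xi_n^j),\qquad \|\psi_n(t)\|_{\mathcal H}\le\frac{AN\|v\|_{\mathcal H}}h .
\]
We claim that $\limsup_n[T_{h,n}f_n]\le\ve$ for each such $h$. We must bound $|\jb{T_{h,n}f_n,\mathcal G_h(z_n)\varphi}|$ for an arbitrary sequence $z_n=(y_n,\xi_n)$.

The operator $\mathcal G_h(z_n)^{-1}T_{h,n}\mathcal G_0(z_n)$ is the propagator with potential $\psi_n(t,x+y_n+2t\xi_n)$. If $|z_n-z_n^j|\to\infty$, the $j$th term of this potential tends to zero boundedly and locally in measure. By Duhamel's formula, such convergence of potentials implies strong convergence of the unitary propagators, and hence of their adjoints. After passing to a subsequence, there are two cases.

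If $z_n$ diverges from every $z_n^j$, the limiting propagator is $e^{ih\Delta}$. The bound then follows from (i).

Otherwise $z_n-z_n^j$ converges for some $j$. The preceding observation, applied to $z_n^j$, gives
\[
\mathcal G_h(z_n^j)^{-1}T_{h,n}f_n\rightharpoonup T_hf^j .
\]
Up to phases, $\mathcal G_h(z_n^j)^{-1}\mathcal G_h(z_n)\varphi$ converges strongly to some $\varphi_z$. The bound follows from (ii), and the claim is proved.

\smallskip
Finally, fix $h$ so small that Lemma \ref{lem:steer} gives $\Q_n(\|X_n(h)-T_{h,n}f_n\|_2\le\ve)\ge1/2$ for every $n$. For large $n$,
\[
\PP([X_n(h)]\le3\ve)\ge\tfrac14\exp\big(-A^2N^2\|v\|_{\mathcal H}^2/h\big).\qedhere
\]
\end{proof}

\subsection{Bootstrap estimates}
Put $\beta_1=\beta-3\ve$ and $\beta_0=(1-\beta)_+$. By \eqref{exp}, we can fix $\ve>0$ so small that
\begin{equation}\label{eps}
\begin{gathered}
\kappa\beta_1-\ve>\max(\tfrac32,\beta),\qquad 3\ve<\min\big(\beta,\ (\kappa-1)\beta_1,\ \beta+(\kappa-1)\beta_1-1\big),\\
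\delta_*:=(1-\sigma)\beta-\sigma\beta_0-4\ve>0 .
\end{gathered}
\end{equation}
For integers $n\ge0$ define
\begin{gather*}
Z_n=\N(X(n)),\qquad Z_n'=\N(\nabla X(n)),\qquad d_n=\sup_{n\le t\le n+1}\|X(t)-S(t,n)X(n)\|_2,\\
g_n=X(n+1)-S(n+1,n)X(n),\qquad g_n'=\nabla X(n+1)-S(n+1,n)\nabla X(n).
\end{gather*}
Then $\|g_n\|_2\le d_n$, and
\begin{equation}\label{duh}
X(n)=S(n)X_0+\sum_{j<n}S(n,j+1)g_j,\qquad \nabla X(n)=S(n)\nabla X_0+\sum_{j<n}S(n,j+1)g_j' .
\end{equation}

Let $\K\ge1$ be the least random constant such that, for all $n\ge0$, $j<n$ and $t\in[n,n+1]$,
\begin{equation}\label{K}
\begin{aligned}
&\N(X(t))\le\K\jb{n}^\ve Z_n,&& d_n\le\K\jb{n}^\ve Z_n^\kappa,\\
&\N(\nabla X(t))\le\K\jb{n}^\ve(1+Z_n'),&&\|g_n'\|_2\le\K\jb{n}^\ve(1+Z_n^{\kappa-1}Z_n'),\\
&\N(S(n)f)\le\K\jb{n}^{\ve-\beta}\|f\|_2&&\text{for }f=X_0,\ \nabla X_0,\\
&\N(S(n,j+1)f)\le\K\jb{n}^\ve\jb{n-j}^{-\beta}\|f\|_2&&\text{for }f=g_j,\ g_j' .
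\end{aligned}
\end{equation}
Apply Lemma \ref{lem:step} conditionally on $\mathcal F_n$, and Theorem \ref{thm:disp} conditionally on $\mathcal F_{j+1}$. For each inequality in \eqref{K}, the least admissible constant then has $L^m_\omega$ norm at most $C_m\jb{n}^{-\ve/2}$. Summing $m$th powers with $m>4/\ve$ gives $\E\K\le C(M,L)$.

\begin{proposition}\label{prop:boot}
For each $\eta>0$ there is $K$ with the following property. For every sufficiently small $\delta>0$ there is $\delta_0>0$ such that, if $\N(X_0)\le\delta_0$, then with probability at least $1-\eta$,
\[
\K\le K\qquad\text{and}\qquad Z_n\le2\delta\jb{n}^{-\beta_1}\quad\text{for all }n .
\]
\end{proposition}

\begin{proof}
Choose $K$ with $\PP(\K>K)\le\eta/2$. On $\{\K\le K\}$, the bound
\begin{equation}\label{linsmall}
\N(S(n)X_0)\le\delta\jb{n}^{-\beta_1}
\end{equation}
holds for $n\ge n_0(K,\delta)$, by \eqref{K}. By \eqref{linN}, $\E\N(S(n)X_0)\le C^n\N(X_0)$. So if $\delta_0$ is small, \eqref{linsmall} also holds for $n<n_0$, outside an event of probability $\eta/2$.

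On the remaining event we argue by induction. Suppose that $Z_j\le2\delta\jb{j}^{-\beta_1}$ for $j<n$. Since $\kappa\beta_1>\max(1,\beta)$, \eqref{duh} and \eqref{K} give
\[
Z_n\le\delta\jb{n}^{-\beta_1}+K^2\jb{n}^{2\ve}\sum_{j<n}\jb{n-j}^{-\beta}Z_j^\kappa\le\delta\jb{n}^{-\beta_1}+CK^2\delta^\kappa\jb{n}^{2\ve-\beta}.
\]
The induction closes once $CK^2\delta^{\kappa-1}\le1$.
\end{proof}

\subsection{Control of the potential energy}
The norm $\N$ controls only time averages of $\|X\|_r$. To remove the truncation we need a bound at every time.

\begin{proposition}\label{prop:pot}
Suppose that $\K,\|\nabla X_0\|_2,A\le K$, and that $Z_n\le A\jb{n}^{-\beta_1}$ for all $n$. Then
\[
\|X(t)\|_r\le C(K)A^{1-\sigma}\jb{t}^{-\delta_*},\qquad t\ge0 .
\]
\end{proposition}

\begin{proof}
By \eqref{duh} and \eqref{K},
\[
Z_n'\le C(K)\jb{n}^{2\ve}\Big(1+\sum_{j<n}\jb{n-j}^{-\beta}\big(1+\jb{j}^{-(\kappa-1)\beta_1}Z_j'\big)\Big).
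\]
We have $\sum_{j<n}\jb{n-j}^{-\beta}\le C\jb{n}^{\beta_0+\ve}$. The second condition in \eqref{eps} gives
\[
\sum_{j<n}\jb{n-j}^{-\beta}\jb{j}^{-(\kappa-1)\beta_1}\le C\jb{n}^{-3\ve}.
\]
Thus $u_n=\jb{n}^{-\beta_0-3\ve}Z_n'$ satisfies $u_n\le C(K)\big(1+\jb{n}^{-\ve}\max_{j<n}u_j\big)$. It follows that $\sup_nu_n\le C(K)$.

Next let $g_\lambda$, $\lambda\in2^{\mathbb N}$, be the inhomogeneous Littlewood--Paley pieces of $g$. At frequencies $O(\lambda)$, the operators $e^{-i\tau\Delta}$ with $|\tau|\le\lambda^{-2}$ are uniformly bounded on $L^r$. Averaging over these $\tau$ gives
\[
\|g_\lambda\|_r\le C\lambda^\sigma\N(g_\lambda)\le C\lambda^\sigma\min\big(\N(g),\ \lambda^{-1}(\N(g)+\N(\nabla g))\big).
\]
Since $0<\sigma<1$, summation yields
\[
\|g\|_r\le C\N(g)^{1-\sigma}\big(\N(g)+\N(\nabla g)\big)^\sigma .
\]
For $t\in[n,n+1]$, \eqref{K} now gives $\|X(t)\|_r\le C(K)\jb{n}^\ve Z_n^{1-\sigma}(1+Z_n')^\sigma$. Inserting the bounds on $Z_n$ and $Z_n'$ proves the claim.
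\end{proof}

\section{Proof of main results}\label{sec5}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $L\in\mathbb N$ and $M=\|X_0\|_2$, and consider $X^L$. Let
\[
\mathcal A=\Big\{\sup_n\jb{n}^{\beta_1}Z_n<\infty\Big\}.
\]
This event is invariant under integer time shifts. Propositions \ref{prop:kick} and \ref{prop:boot} and the Markov property give $\PP(\mathcal A)\ge c>0$, uniformly over $H^1$ data with $L^2$ norm at most $M$. The mass is conserved, so $\PP(\mathcal A\,|\,\mathcal F_n)\ge c$ for all $n$. By L\'evy's zero--one law these conditional probabilities converge to $\mathbf 1_{\mathcal A}$. Hence $\PP(\mathcal A)=1$.

Since $\K<\infty$ almost surely, Proposition \ref{prop:pot} gives $\|X^L(t)\|_r=O(t^{-\delta_*})$. By \eqref{K} and \eqref{eps}, $\sum_{j\ge n}d_j=O(n^{-1/2})$. The operators $S(j)$ are unitary, so we may define
\[
X_+=X_0+\sum_{j\ge0}S(j+1)^{-1}g_j .
\]
By \eqref{duh}, for $t\in[n,n+1]$,
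\[
\|X^L(t)-S(t)X_+\|_2\le d_n+\|X^L(n)-S(n)X_+\|_2\le2\sum_{j\ge n}d_j .
\]
Thus, almost surely, every $X^L$ satisfies the estimates in (S). If (C) fails, then $\tau_L=\infty$ and $X=X^L$ for some $L$, so (S) holds. The two alternatives clearly exclude each other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(i)]
Take $L=1$ and $\ve_0\le1$. Gagliardo--Nirenberg's inequality gives $\N(X_0)\le CM^{1-s_0}\ve_0^{s_0}$. Choose $K$ as in Proposition \ref{prop:boot}. Then choose $\delta$ so small that the bound of Proposition \ref{prop:pot}, with $A=2\delta$, is less than $1$. If $\ve_0$ is small, then $\tau_1=\infty$ with probability at least $1-\eta$. On this event (S) holds almost surely.
\end{proof}

For the remaining assertions, assume $(A2)$ and fix $X_0\in\Sigma$ with $M=\|X_0\|_2>0$. Let $\Sigma_M=\{g\in\Sigma:\|g\|_2=M\}$ and
\[
\mathcal O(a,a')=\{g\in\Sigma_M:\|\nabla g\|_2<a,\ \|xg\|_2<a'\}.
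\]
Write $\PP_g$ for the law of the maximal solution with datum $g$. Call a Borel set $\mathcal U\subset\Sigma_M$ \emph{saturated} if it contains every $g\in\Sigma_M$ such that $\PP_g(t<\tau^*,\ X(t)\in\mathcal U)>0$ for some $t>0$. By the Markov property, the sets
\[
\mathcal U_{\rm S}=\{g\in\Sigma_M:\PP_g(\text{(C) fails})>0\},\qquad \mathcal U_{\rm B}=\{g\in\Sigma_M:\PP_g(\tau^*<\infty)>0\}
\]
are saturated.

\begin{lemma}[Dilations]\label{lem:dil}
There is $C_*=C_*(X_0)$ such that every saturated set containing $\mathcal O(C_*/\lambda,C_*\lambda)$ for some $\lambda>0$ also contains $X_0$.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be saturated.

\smallskip\noindent(i) \emph{Quadratic phases.} We show that if $\mathcal U$ contains an open subset $\mathcal O$ of $\Sigma_M$, then it contains $e^{-ib|x|^2}\mathcal O$ for every $b\in\R$.

Let $e^{ib|x|^2}g\in\mathcal O$. Choose a real even function $w$ with $w(0)=1$ and $\hat w\in C_c^\infty$, and put $v_R=b|x|^2w(x/R)$. By $(A2)$, $v_R\in\mathcal H$ for large $R$. Since $|\nabla v_R|\le C|x|$, dominated convergence gives $e^{iv_R}g\to e^{ib|x|^2}g$ in $\Sigma$. Fix $R$ with $e^{iv_R}g\in\mathcal O$.

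Apply Lemma \ref{lem:steer} with $\psi=v_R/h$. First take $L$ large in terms of the bound on $u$, and then take $h$ small. With positive probability, $\tau_L>h$ and $X(h)\in\mathcal O$. So $g\in\mathcal U$.

\smallskip\noindent(ii) \emph{A short flight.} Put $R_0=\|X_0\|_\Sigma+1$, so that $X_0\in\mathcal O(R_0,R_0)$. For small $h>0$ define $b$ by $1+4bh=\lambda$, and let
\[
J=(1+4bt)\nabla-2ibx,\qquad J'=x+2it\nabla .
\]
Start from $g\in e^{ib|x|^2}\mathcal O(R_0,R_0)$. At $t=0$, both $Jg$ and $J'g$ have $L^2$ norm less than $R_0$. On $[0,h]$ the number $1+4bt$ lies between $1$ and $\lambda$. Apply \eqref{linS}, \eqref{Jeq} and the last assertion of Lemma \ref{lem:lin}. They give a constant $C_*$, independent of $\lambda$ and $L$, such that for $h\le h(\lambda,L)$,
\[
\PP\Big(\sup_{t\le h}\big(\|JX^L(t)\|_2+\|J'X^L(t)\|_2\big)<C_*\Big)\ge\frac12 .
\]

On this event, Gagliardo--Nirenberg's inequality gives $\|X^L(t)\|_r\le CM^{1-s_0}(C_*/\min(1,\lambda))^{s_0}$ on $[0,h]$. We choose $L$ larger than this number, so that $X=X^L$ on $[0,h]$. We also take $2h\le\lambda$. At time $h$ we have
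\[
\nabla-2i(b/\lambda)x=\lambda^{-1}J,\qquad x=\lambda J'-2ihJ .
\]
Hence $X(h)\in e^{ib|x|^2/\lambda}\mathcal O(C_*/\lambda,C_*\lambda)$ on this event.

If $\mathcal U$ contains $\mathcal O(C_*/\lambda,C_*\lambda)$, it contains this last set by (i). By saturation it contains $e^{ib|x|^2}\mathcal O(R_0,R_0)$. By (i) again, it contains $X_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(ii) and (iii)]
The case $X_0=0$ of (ii) is trivial. Otherwise, part (i) shows that $\mathcal O(C_*/\lambda,C_*\lambda)\subset\mathcal U_{\rm S}$ for large $\lambda$. Lemma \ref{lem:dil} and Theorem \ref{thm1} give (ii), and with it the upper bound in (iii).

It remains to show that $\mathcal O(C_*/\lambda,C_*\lambda)\subset\mathcal U_{\rm B}$ for small $\lambda$, when $\alpha:=d(p-1)>4$. Put
\[
\mathcal E=\frac12\|\nabla X\|_2^2-\frac1r\|X\|_r^r,\qquad V=\|xX\|_2^2,\qquad P=\operatorname{Im}\int\bar X\,x\cdot\nabla X .
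\]
Start from $g\in\mathcal O(C_*/\lambda,C_*\lambda)$ with $\lambda\le1$. Then $V(0)$ and $|P(0)|$ are at most $C_*^2$. At least three quarters of the mass of $g$ lies in $|x|\le2C_*\lambda/M$. H\"older's inequality therefore gives $\|g\|_r\ge c\lambda^{-s_0}$. Since $s_0r=\alpha/2>2$,
\[
\mathcal E(0)\le C\lambda^{-2}-c\lambda^{-\alpha/2}\longrightarrow-\infty\qquad(\lambda\to0).
\]

On $[0,\tau^*)$, the functions $X$, $\nabla X$ and $J'X$ lie locally in $C(L^2)\cap L^{q_0}L^r$. It\^o's formula for regularizations of $X$ then gives, as in \cite{dD05}, the energy and virial identities
\begin{equation}\label{ito}
d\mathcal E=\tfrac12c_\nu M^2dt+dN_1,\qquad dV=4P\,dt,\qquad dP=\big(\alpha\mathcal E-(\tfrac\alpha2-2)\|\nabla X\|_2^2\big)dt+dN_2,
\end{equation}
where
\[
dN_1=\sum_l\Big(\operatorname{Im}\int\bar X\,\nabla\phi_l\cdot\nabla X\Big)dB_l,\qquad dN_2=\sum_l\Big(\int x\cdot\nabla\phi_l\,|X|^2\Big)dB_l .
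\]
With $c_1=c_\nu M^2$, the quadratic variations satisfy $d\jb{N_1}\le c_1\|\nabla X\|_2^2dt$ and $d\jb{N_2}\le c_1V\,dt$. By the exponential martingale inequality, with probability at least $1-2e^{-2}$,
\[
N_i(t)\le c_1+\jb{N_i}_t/c_1\qquad\text{for all }t<\tau^*,\quad i=1,2 .
\]

Let $T=\frac12-\frac2\alpha>0$, and suppose that $\tau^*>T$ at some point of this event. For $t\le T$,
\[
\mathcal E(t)\le\mathcal E(0)+2c_1+\int_0^t\|\nabla X\|_2^2\,ds .
\]
Insert this in the identity for $P$. The gradient terms have a nonpositive sum, because $\alpha T=\frac\alpha2-2$. Hence
\[
\tfrac14V'(t)\le C_*^2+c_1+\alpha\big(\mathcal E(0)+2c_1\big)t+\int_0^tV\,ds .
\]
For small $\lambda$ we have $\mathcal E(0)+2c_1\le0$. Gronwall's lemma then bounds $V$ on $[0,T]$, independently of $\lambda$. Integrating once more gives $V(T)\le C+2\alpha T^2\mathcal E(0)$, which is negative for small $\lambda$. This is impossible, so $\PP_g(\tau^*\le T)\ge1-2e^{-2}$. Lemma \ref{lem:dil} now gives $X_0\in\mathcal U_{\rm B}$.
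\end{proof}

\begin{thebibliography}{99}
\bibitem{BN} G. Bal, A. Nair, Complex Gaussianity of long-distance random wave processes, arXiv:2402.17107.
\bibitem{BC} O. Bang, P. L. Christiansen, F. If, K. \O. Rasmussen, Y. B. Gaididei, Temperature effects in a nonlinear model of monolayer Scheibe aggregates, Phys. Rev. E 49 (1994).
\bibitem{BP} K. Beauchard, E. Pozzoli, Examples of small-time controllable Schr\"odinger equations, preprint (2024).
\bibitem{dD05} A. de Bouard, A. Debussche, Blow-up for the stochastic nonlinear Schr\"odinger equation with multiplicative noise, Ann. Probab. 33 (2005).
\bibitem{BM} Z. Brze\'zniak, A. Millet, On the stochastic Strichartz estimates and the stochastic nonlinear Schr\"odinger equation on a compact Riemannian manifold, Potential Anal. 41 (2014).
\bibitem{CW} T. Cazenave, F. B. Weissler, Rapidly decaying solutions of the nonlinear Schr\"odinger equation, Comm. Math. Phys. 147 (1992).
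\bibitem{CM} G. Chen, A. Moutinho, Asymptotic stability of multi-solitons for 1d supercritical NLS, arXiv:2509.03637.
\bibitem{CMM} R. C\^ote, Y. Martel, F. Merle, Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations, Rev. Mat. Iberoam. 27 (2011).
\bibitem{DP} D. A. Dawson, G. C. Papanicolaou, A random wave process, Appl. Math. Optim. 12 (1984).
\bibitem{FW} C. Fan, J. Wang, On blow up NLS with a multiplicative noise, arXiv:2601.19330.
\bibitem{FXZ} C. Fan, W. Xu, Z. Zhao, Long time behavior of stochastic NLS with a small multiplicative noise, arXiv:2111.07212.
\bibitem{Fa} A. Fannjiang, Nonlinear Schr\"odinger equation with a white-noise potential: phase-space approach to spread and singularity, arXiv:nlin/0503059.
\bibitem{GS} J. Garnier, K. S\o lna, Fourth-moment analysis for wave propagation in the white-noise paraxial regime, Arch. Ration. Mech. Anal. 220 (2016).
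\bibitem{HRZ} S. Herr, M. R\"ockner, D. Zhang, Scattering for stochastic nonlinear Schr\"odinger equations, Comm. Math. Phys. 368 (2019).
\bibitem{Ho} F. Hornung, The nonlinear stochastic Schr\"odinger equation via stochastic Strichartz estimates, J. Evol. Equ. 18 (2018).
\bibitem{JK} A. M. Jayannavar, N. Kumar, Nondiffusive quantum transport in a dynamically disordered medium, Phys. Rev. Lett. 48 (1982).
\bibitem{MRRY} A. Millet, A. D. Rodriguez, S. Roudenko, K. Yang, Behavior of solutions to the 1D focusing stochastic nonlinear Schr\"odinger equation with spatially correlated noise, arXiv:2006.10695.
\bibitem{NS} K. Nakanishi, W. Schlag, Global dynamics above the ground state energy for the cubic NLS equation in 3D, Calc. Var. Partial Differential Equations 44 (2012).
\bibitem{Na} J. Nash, Continuity of solutions of parabolic and elliptic equations, Amer. J. Math. 80 (1958).
\bibitem{NVW} J. van Neerven, M. Veraar, L. Weis, Stochastic integration in Banach spaces: a survey, in \emph{Stochastic Analysis: A Series of Lectures}, Birkh\"auser, 2015.
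\bibitem{RSSZ} M. R\"ockner, Y. Su, Y. Sun, D. Zhang, Multi-solitons to focusing mass-supercritical stochastic nonlinear Schr\"odinger equations, arXiv preprint (October 2025).
\bibitem{RSZ} M. R\"ockner, Y. Su, D. Zhang, Multi solitary waves to stochastic nonlinear Schr\"odinger equations, Probab. Theory Related Fields 186 (2023).
\bibitem{T03} T. Tao, A sharp bilinear restriction estimate for paraboloids, Geom. Funct. Anal. 13 (2003).
\bibitem{T07} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, Dyn. Partial Differ. Equ. 4 (2007).
\bibitem{TVV} T. Tao, A. Vargas, L. Vega, A bilinear approach to the restriction and Kakeya conjectures, J. Amer. Math. Soc. 11 (1998).
\end{thebibliography}

\end{document}
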